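\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\Ex}{\mathbb E}
\newcommand{\hk}{\mathfrak h_k}
\newcommand{\dm}{d_{\max}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\eg}{\mathrm{eg}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\one}{\mathbf 1}

\title{A transfer principle to minors and optimal eigenvalue estimates for graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the Laplacian eigenvalues of a graph in terms of its complete minors. Let $\hk(G)$ be the largest value of $h_1^2+\dots+h_k^2$ such that the disjoint union of $K_{h_1},\dots,K_{h_k}$ is a minor of $G$. We prove that if $G$ has $n$ vertices and maximum valence $\dm$, then
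$$\lambda_k(G)\le C\,\frac{\dm\,\hk(G)}{n}$$
for a universal constant $C$. Since $\hk(G)=O(g+k)$ in genus $g$, this contains the theorem of Amini and Cohen-Steiner and its recent refinements. For $K_h$-minor-free graphs it gives the optimal bound $O(\dm h^2k/n)$. This removes a factor $\log^2h$ from the estimate of Kolbe and Spalding-Jamieson, and establishes the conjecture of Spielman and Teng on excluded minors with the best possible exponent. The normalized, Steklov and reweighted spectra satisfy corresponding bounds.
\end{abstract}

\maketitle

\section{Introduction}

Small Laplacian eigenvalues are what allows spectral algorithms to find good cuts in a graph, and one would like to read their presence from the structure of the graph. Spielman and Teng \cite{ST} showed that the Fiedler value of a planar graph with $n$ vertices and maximum valence $\dm$ is $O(\dm/n)$. They conjectured the bound $O(\dm g/n)$ in genus $g\geq 1$, and a bound $O(\dm h^c/n)$, for some absolute exponent $c$, for graphs with no $K_h$ minor.

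The question for the genus is now well understood. After work of Kelner \cite{Ke}, Biswal, Lee and Rao \cite{BLR}, and Kelner, Lee, Price and Teng \cite{KLPT}, Amini and Cohen-Steiner \cite{ACS} proved that the $k$-th normalized eigenvalue is $O(\dm(g+k)/n)$, by transferring to graphs a theorem of Hassannezhad \cite{Ha} on surfaces. Pl\"umer \cite{Pl} extended their result to weighted graphs. Recently Zhan and Zhou \cite{ZZ}, and Kolbe and Spalding-Jamieson \cite{KS}, obtained the same bound for the standard Laplacian, where it is optimal. All these results with an additive dependence on $g$ and $k$ rest on the conformal geometry of surfaces.

No such geometry is available when a minor is excluded, and the known estimates come from multicommodity flows. The bound $O(\dm h^6\log h\cdot k/n)$ was proved in \cite{BLR} for $k=1$ and in \cite{KLPT} for all $k$. The best bound so far is $O(\dm h^2\log^2h\cdot k/n)$, proved in \cite{KS}, where it is left open whether the exponent $c=2$ can be reached, already for $k=1$. The analogous question for separators, due to Alon, Seymour and Thomas \cite{AST}, was just settled by Conroy, Le and Spalding-Jamieson \cite{CLS} and by Lin \cite{Lin}. Their separators have size $O(h\sqrt n)$; used as a test set, such a separator only bounds the Fiedler value by $O(\dm h/\sqrt n)$.

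In this paper we prove a single inequality, valid for all graphs, which gives the optimal estimate in both settings. The proof uses no surface. We transfer the spectral information from a graph to one of its minors, and then build complete minors at random.

\subsection{Statement of the main theorem}
Let $G=(V,E)$ be a finite simple connected graph on $n\ge2$ vertices. We write $0=\lambda_0(G)<\lambda_1(G)\le\dots\le\lambda_{n-1}(G)$ for the eigenvalues of its Laplacian, and $\lambda_k^{\nr}(G)$ for those of its normalized Laplacian. For any graph $G$ and any $k\ge1$, put
$$\hk(G):=\max\bigl\{\,h_1^2+\dots+h_k^2\ :\ K_{h_1}\sqcup\dots\sqcup K_{h_k}\text{ is a minor of }G\,\bigr\},$$
where the $h_i$ are non-negative integers. Thus $\mathfrak h_1$ is the square of the Hadwiger number, and $\hk(G)\ge k$ for $k\le n$.

\begin{thm}\label{thm:main}
There is a universal constant $C$ such that, for every $G$ as above and every $1\le k\le n-1$,
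$$\lambda_k(G)\le C\,\frac{\dm\,\hk(G)}{n}\qquad\text{and}\qquad\lambda_k^{\nr}(G)\le C\,\frac{\dm\,\hk(G)}{|E|}.$$
\end{thm}

Denote by $\eg(G)$ the Euler genus of $G$, which is at most twice its orientable genus.

\begin{cor}\label{cor:main}
For a universal constant $C$, and all $1\le k\le n-1$:
\begin{enumerate}[\rm(a)]
\item if $G$ has no $K_h$ minor, then $\lambda_k(G)\le C\,\dm h^2k/n$;
\item $\lambda_k(G)\le C\,\dm(\eg(G)+k)/n$.
\end{enumerate}
\end{cor}

Part (a) is the main new case. Part (b) recovers the bounds of \cite{ACS,KS,ZZ}, and applies equally to non-orientable surfaces. The parameter $\hk$ explains why the dependence on $k$ is additive in (b) but not in (a), a contrast pointed out in \cite{ACS}: disjoint complete minors have to share the genus, whereas a $K_h$-minor-free graph may contain many copies of $K_{h-1}$. Both parts, and the theorem itself, are tight up to the constant, see Remark~\ref{rem:tight}. Our constant is very large and we have not tried to reduce it.

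\subsection{Networks and the transfer principle}
A \emph{network} $(G,c)$ is a finite graph, not necessarily connected, with a conductance $c_{uv}\ge0$ on each edge. The \emph{valence} of a vertex $v$ is $c(v)=\sum_uc_{uv}$, and the \emph{energy} of $f:V\to\R$ is
$$\E(f)=\sum_{uv\in E}c_{uv}\bigl(f(u)-f(v)\bigr)^2 .$$
For $\mu:V\to\R_{\ge0}$ put $\|f\|_\mu^2=\sum_v\mu(v)f(v)^2$. We define $\lambda_k(c,\mu)$ as the supremum of the numbers $\lambda$ such that $\E(f)\ge\lambda\|f\|_\mu^2$ on some subspace of $\R^V$ of codimension at most $k$. If the support of $\mu$ has more than $k$ points, the supremum is attained and is the usual $k$-th eigenvalue. Otherwise it is infinite. Theorem~\ref{thm:main} is a special case of the following statement.

\begin{thm}\label{thm:weighted}
There is a universal constant $C$ such that, if $(G,c)$ has valences at most $D$, $k\geq1$, and the support of $\mu$ has more than $k$ points, then
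$$\sum_{v\in V}\min\bigl\{\lambda_k(c,\mu)\,\mu(v),\,2D\bigr\}\le C\,D\,\hk(G).$$
\end{thm}

Call a network \emph{unit} if its valences are at most one. Our transfer principle replaces a measure, however thinly it is spread, by a set of \emph{terminals} of mass one in a minor.

\begin{thm}\label{thm:transfer}
Let $(G,c)$ be a unit network and let $m:V\to[0,2]$ satisfy $\lambda_k(c,m)\ge1$. There are a unit network $(G',c')$, with $G'$ a minor of $G$, and a set $T\subseteq V(G')$ such that
$$m(V)\le1920\,|T|+2k\qquad\text{and}\qquad\lambda_k(c',\one_T)\ge\tfrac1{192}.$$
\end{thm}

We then show that half of the terminals lie in at most $k$ disjoint subnetworks, in each of which they are linked in the following sense. Throughout the paper, $\sigma:=1/80$.

\begin{defi}
A set $T$ of vertices of a network is \emph{$\beta$-linked} if $\E(f)\ge\beta\min(|A|,|B|)^{1-\sigma}$ whenever $A,B\subseteq T$ and $f$ equals $1$ on $A$ and $0$ on $B$.
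\end{defi}

\begin{thm}\label{thm:clique}
For every $\beta>0$ there is $\alpha>0$ such that a unit network with a $\beta$-linked set $T$ has a $K_h$ minor with $h^2\ge\alpha|T|$.
\end{thm}

For all the vertices of a bounded degree expander, this conclusion is known \cite{KR,KN}. Here the expansion may decay polynomially, and the network may be arbitrarily larger than $T$.

Several of our tools have a long history. Disjoint capacitors were used to bound eigenvalues in \cite{Ko,GNY}. The duality between $\ell^2$ vertex congestion and metrics comes from \cite{BLR,KLPT}, and minors are assembled from independent random paths in \cite{BLR,KL,KS}. The splitting in Section~\ref{sec:split} is in the spirit of the sublinear expanders of \cite{KSz}. Correlating the two ends of a random path in order to save a logarithm is also central to \cite{CLS,Lin}, in a different form; we do not use their results.

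\subsection{Organization of the paper}
Section~\ref{sec:transfer} contains the proof of Theorem~\ref{thm:transfer} and the splitting into linked sets. Theorem~\ref{thm:clique} is proved in Section~\ref{sec:clique}. In Section~\ref{sec:main} we deduce the eigenvalue estimates and show that they are tight. Section~\ref{sec:appl} gives applications to other spectra and to spectral partitioning.

\section{Transfer to a minor}\label{sec:transfer}

\subsection{Energy on networks}\label{sec:prel}
Edges of conductance zero are always discarded. Write $\Delta f(v)=\sum_uc_{uv}(f(v)-f(u))$. Expanding both sides edge by edge gives the ground state identity
\begin{equation}\label{eq:ground}
\E(fg)=\sum_{uv\in E}c_{uv}f(u)f(v)\bigl(g(u)-g(v)\bigr)^2+\sum_{v\in V}g(v)^2f(v)\,\Delta f(v).
\end{equation}

\begin{lemma}\label{lem:disjoint}
Suppose that $\lambda_k(c,\mu)\ge\lambda$. In any family of functions with pairwise disjoint supports, all but at most $k$ members $\psi$ satisfy $2\E(\psi)\ge\lambda\|\psi\|_\mu^2$.
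\end{lemma}

\begin{proof}
On each edge at most two members are non-constant, so $\E(\sum t_i\psi_i)\le2\sum t_i^2\E(\psi_i)$. Hence $k+1$ exceptions would span a $(k+1)$-dimensional space on which $\E(f)<\lambda\|f\|^2_\mu$ for all $f\neq0$.
\end{proof}

We recall the \emph{trace} of a network on a set $X\subseteq V$. Discard the components that do not meet $X$. For $x\in X$, let $H_x$ be the function which equals $\one_x$ on $X$ and is harmonic off $X$. These functions are non-negative and sum to $1$. The numbers $\hat c_{xy}=\sum_uc_{xu}H_y(u)$, for $x\ne y$, are symmetric and define a network on $X$, whose energy we denote by $\hat\E$. The harmonic extension $\sum_x g(x)H_x$ of $g:X\to\R$ has the least energy among all extensions of $g$, and this energy is $\hat\E(g)$. In particular
\begin{equation}\label{eq:tracedeg}
\hat c(x)=\sum_uc_{xu}\bigl(1-H_x(u)\bigr)=\E(H_x)\le c(x).
\end{equation}

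\subsection{Proof of Theorem~\ref{thm:transfer}}
The hypothesis passes to unions of components. We discard the components of mass zero, so that $Q(f):=\E(f)+\|f\|_m^2$ is positive definite. For $W\subseteq V$, let $f_W$ minimize $Q$ among the functions equal to $1$ on $W$, and put
$$\capa(W)=Q(f_W),\qquad e_W=\Delta f_W+mf_W .$$
The function $e_W$ vanishes off $W$. By the maximum principle, $0\le f_W\le1$ and $e_W\ge0$, and $f_W$ is positive on each component meeting $W$. Summation by parts gives
\begin{equation}\label{eq:cap}
\capa(W)=e_W(W)=\sum_vm(v)f_W(v).
\end{equation}
If $W\subseteq W'$, then $f_W\le f_{W'}$, and so $e_{W'}\le e_W$ on $W$. Moreover $Q(f_{W'}-f_W)=\capa(W')-\capa(W)$, since $\sum f_{W'}e_W=\capa(W)$. Finally, testing with $f_W+(1-f_W(v))\one_v$ shows that
\begin{equation}\label{eq:onevertex}
\capa(W\cup\{v\})\le\capa(W)+Q(\one_v)\le\capa(W)+3 .
\end{equation}

\medskip\noindent\emph{Choice of the sets to be contracted.}
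Start with $W_0=\emptyset$. Given $W_{i-1}$, look for a connected set $U\subseteq\{f_{W_{i-1}}<1/4\}$ with $\capa(W_{i-1}\cup U)\ge\capa(W_{i-1})+1$. If there is one, let $U_i$ be an inclusion-minimal such set and put $W_i=W_{i-1}\cup U_i$. The sets $U_i$ are disjoint. Some vertex can be removed from $U_i$ leaving a connected or empty set, so \eqref{eq:onevertex} shows that $\varphi_i:=f_{W_i}-f_{W_{i-1}}$ satisfies $1\le Q(\varphi_i)\le4$. Let the process stop after $r$ steps, and write $W=W_r$ and $f=f_W$. Then $r\le\capa(W)\le4r$.

We claim that
\begin{equation}\label{eq:r}
m(V)\le160r+2k .
\end{equation}
Let $Z$ run over the components of the subgraph induced on $\{f<1/4\}$, and put $\psi_Z=(1/4-f)\one_Z$. Since the process has stopped, \eqref{eq:cap} gives
$$1>\capa(W\cup Z)-\capa(W)=\sum m\,(f_{W\cup Z}-f)\ge\tfrac34m(Z),$$
so $\|\psi_Z\|_m^2\le1/12$. No edge joins two of these components, so $\sum_Z\E(\psi_Z)=\E((1/4-f)_+)\le4r$. By Lemma~\ref{lem:disjoint}, $\sum_Z\|\psi_Z\|_m^2\le8r+k/12$. On the other hand $(1/4-f)_+^2\ge1/16-f/2$, so this sum is at least $m(V)/16-2r$ by \eqref{eq:cap}. This proves \eqref{eq:r}. If $r=0$ we take $T=\emptyset$. Otherwise we discard the components that do not meet $W$.

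\medskip\noindent\emph{Contraction.}
Contract each $U_i$ to a vertex $x_i$, adding up the conductances of parallel edges. Call the resulting network $(G',c)$ and put $X=\{x_1,\dots,x_r\}$. We identify functions on $G'$ with functions on $G$ that are constant on each $U_i$; this preserves the energy.

The function $\varphi_i$ vanishes on $W_{i-1}$ and exceeds $3/4$ on $U_i$. On $U_j$ with $j>i$ we have $\varphi_i\le f_{W_{j-1}}<1/4$. So $\min\{1,(2\varphi_i-1/2)_+\}$ equals $1$ on $U_i$ and $0$ on all other $U_j$. In the trace of $(G',c)$ on $X$ we therefore have
\begin{equation}\label{eq:16}
\hat c(x_i)\le4Q(\varphi_i)\le16 .
\end{equation}
Also $4\ge Q(\varphi_i)=\sum_{U_i}\varphi_i\,e_{W_i}\ge\frac34e_W(U_i)$, so $e_W(U_i)\le6$. Let $T=\{x_i:e_W(U_i)\ge1/2\}$. From $r\le e_W(W)\le6|T|+r/2$ we get $r\le12|T|$. With \eqref{eq:r}, this is the first assertion of the theorem.

Applying \eqref{eq:ground} to the product $f\cdot(g/f)$ gives $Q(g)\ge\sum_We_Wg^2$ for every $g$. By hypothesis, $Q\le2\E$ on a subspace of codimension at most $k$. Hence
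\begin{equation}\label{eq:trace}
\sum_{x\in T}g(x)^2\le4\E(g)
\end{equation}
for all $g$ in a subspace $\mathcal W\subseteq\R^{V(G')}$ of codimension at most $k$.

\medskip\noindent\emph{Reduction of the valences.}
The vertices of $X$ may have large valence. Put $\tilde c_{xu}=c_{xu}(1-H_x(u))$ for $x\in X$, and $\tilde c=c$ on the edges that avoid $X$. This is consistent on edges with both ends in $X$, which keep their conductance. By \eqref{eq:tracedeg} and \eqref{eq:16}, all valences of $\tilde c$ are at most $16$.

Let $g$ be a function on $G'$ and let $\phi$ be the $c$-harmonic extension of $g|_X$. For $x\in X$, the Cauchy--Schwarz inequality gives
$$\bigl(\phi(x)-\phi(u)\bigr)^2=\Bigl(\sum_{y\ne x}H_y(u)\bigl(\phi(x)-\phi(y)\bigr)\Bigr)^2\le\bigl(1-H_x(u)\bigr)\sum_{y\neq x}H_y(u)\bigl(\phi(x)-\phi(y)\bigr)^2 .$$
Thus $\phi$ is constant on the edges where $\tilde c=0$, and summing over the other edges,
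$$\sum_{uv}\frac{c_{uv}^2}{\tilde c_{uv}}\bigl(\phi(u)-\phi(v)\bigr)^2\le\E(\phi)+\sum_{x\in X}\sum_{y\ne x}\hat c_{xy}\bigl(\phi(x)-\phi(y)\bigr)^2=3\E(\phi).$$
Since $\phi$ is harmonic off $X$, we have $\E(\phi)=\sum c_{uv}(\phi(u)-\phi(v))(g(u)-g(v))$. By Cauchy--Schwarz again, $\E(\phi)\le3\tilde\E(g)$, where $\tilde\E$ is the energy for $\tilde c$. The condition $\phi\in\mathcal W$ defines a subspace of functions $g$ of codimension at most $k$, on which \eqref{eq:trace} gives $\sum_Tg^2\le12\tilde\E(g)$. The theorem follows with $c'=\tilde c/16$. \qed

\subsection{Splitting into linked sets}\label{sec:split}

\begin{prop}\label{prop:split}
There is a universal constant $\beta>0$ with the following property. Let $(G,c)$ be a unit network and $T\subseteq V$ a set with $\lambda_k(c,\one_T)\ge1/192$. Then there are at most $k$ vertex-disjoint subgraphs of $G$, each with conductances making it a unit network with a $\beta$-linked set $T_i$, such that $\sum_i|T_i|\ge|T|/2$.
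\end{prop}

\begin{proof}
Assume $T\neq\emptyset$, and put $\eta=\sigma/2$ and $\kappa=1/768$. Consider all partitions $(T_i)$ of $T$ into non-empty sets, together with functions $\psi_i:V\to[0,1]$ with pairwise disjoint supports such that $\psi_i=1$ on $T_i$. By compactness we may choose these data to minimize
$$\sum_i\bigl(\E(\psi_i)-\kappa|T_i|^{1-\eta}\bigr).$$
The trivial partition with $\psi=1$ gives a negative value, so $\sum\E(\psi_i)\le\kappa|T|$. By Lemma~\ref{lem:disjoint}, all but at most $k$ indices satisfy $|T_i|\le384\,\E(\psi_i)$. The exceptional indices therefore account for at least half of $T$.

Fix $i$ and write $\psi=\psi_i$. On the support $V_i$ of $\psi$, take the conductances $c_{uv}\psi(u)\psi(v)$. They define a unit network, with energy $\E_i$. It remains to prove that $T_i$ is $\beta$-linked in it.

We have $\Delta\psi\ge0$ on $V_i$. This is clear where $\psi=1$, and $\Delta\psi=0$ where $0<\psi<1$, by minimality. Let $A\subset T_i$ with $0<|A|\le|T_i|/2$, and let $g:V_i\to[-1,1]$ equal $1$ on $A$ and $-1$ on $T_i\setminus A$. We may replace $\psi$ by the two functions $(\psi g)_+$ and $(\psi g)_-$. By \eqref{eq:ground},
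$$\E((\psi g)_+)+\E((\psi g)_-)\le\E(\psi g)\le\E_i(g)+\sum_{V_i}\psi\Delta\psi=\E_i(g)+\E(\psi).$$
Minimality, and then concavity of $t\mapsto t^{1-\eta}$, yield
$$\E_i(g)\ge\kappa\bigl(|A|^{1-\eta}+|T_i\setminus A|^{1-\eta}-|T_i|^{1-\eta}\bigr)\ge\kappa\eta\,|A|^{1-\eta}.$$
Take $g$ harmonic off $T_i$. Then this says that in the trace $\hat c$ of our network on $T_i$, the edges leaving $A$ have total conductance at least $\beta_0|A|^{1-\eta}$, where $\beta_0=\kappa\eta/4$.

We conclude by the classical passage from an isoperimetric to a Sobolev inequality \cite{Va}. Let $w:T_i\to\R_{\geq0}$ be supported on at most half of $T_i$. Put $p=(2-2\eta)/(1-2\eta)$ and $N=\sum w^{2p-2}=\sum w^{p/(1-\eta)}$. By Minkowski's inequality, the coarea formula, and Cauchy--Schwarz together with $\hat c(x)\le1$,
$$\beta_0N^{1-\eta}\le\beta_0\int_0^\infty|\{w^p>t\}|^{1-\eta}dt\le\sum_{\{x,y\}}\hat c_{xy}\,|w(x)^p-w(y)^p|\le p\,\hat\E(w)^{1/2}N^{1/2}.$$
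So $\hat\E(w)\ge(\beta_0/p)^2N^{1-\sigma}$. Now let $f:V_i\to\R$ equal $1$ on $A\subseteq T_i$ and $0$ on $B\subseteq T_i$. One of the restrictions of $(2f-1)_+$ and $(1-2f)_+$ to $T_i$ is supported on at most half of $T_i$. For this function $w$ we have $N\ge\min(|A|,|B|)$ and $\hat\E(w)\le4\E_i(f)$. Hence $\beta=(\beta_0/2p)^2$ works.
\end{proof}

\section{Complete minors from linked sets}\label{sec:clique}

In this section $(G,c)$ is a unit network with a $\beta$-linked set $T$ of $M$ terminals. Subsets of $T$ are $\beta$-linked, and $K_1$ is a minor of any non-empty graph. To prove Theorem~\ref{thm:clique} we may thus assume that $M$ is a power of two, as large as we wish in terms of $\beta$. All terminals lie in one component, and we discard the others.

Paths that join independent random terminals cross each other too often for our purpose. We first construct random paths whose ends are only partly independent. We then assemble them into trees, in which the more expensive paths are the rarer ones. The trees will form the branch sets of the minor, and random stars will supply its edges.

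\subsection{Random paths of small load}
Consider probability measures $\nu$ on the oriented paths of $G$ with both ends in $T$, a single vertex being allowed. For an integer $1\le q\le M$, say that $\nu$ is \emph{$q$-mixing} if it is invariant under reversal, the first vertex is uniform on $T$, and each ordered pair of ends has probability at most $1/(qM)$. The \emph{load} of $\nu$ is the function $\ell_\nu(v)=\nu\{\gamma:v\in\gamma\}$. Two independent paths with laws $\nu$ and $\nu'$ share a vertex with probability at most $\|\ell_\nu\|_2\|\ell_{\nu'}\|_2$.

\begin{prop}\label{prop:paths}
There is $\Lambda=\Lambda(\beta)\ge1$ such that for each $1\le q\le M$, some $q$-mixing measure satisfies $\|\ell_\nu\|_2^2\le\Lambda q^{2\sigma}/M$.
\end{prop}

\begin{proof}
Implied constants in this proof depend only on $\beta$. The $q$-mixing measures form a non-empty compact convex set. Let $\nu$ minimize $\|\ell_\nu\|_2$, and put $s=\ell_\nu/\|\ell_\nu\|_2$. Then $\|\ell_\nu\|_2\le\langle s,\ell_{\nu'}\rangle$ for every $q$-mixing $\nu'$. It suffices to find one with $\langle s,\ell_{\nu'}\rangle=O(q^\sigma M^{-1/2})$.

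Give each edge $uv$ the length $s(u)+s(v)$, and let $d$ be the resulting pseudometric. If the functions $\psi_y$ have disjoint supports and are $1/t$-Lipschitz for $d$, then
\begin{equation}\label{eq:lip}
\sum_y\E(\psi_y)\le\frac2{t^2}\sum_{uv}c_{uv}\bigl(s(u)+s(v)\bigr)^2\le\frac4{t^2}.
\end{equation}

\emph{Claim. If $R\subseteq T$ and $|R|\ge2q$, some ball of radius $O(q^\sigma|R|^{-1/2})$ contains at least $q$ points of $R$.}

Let $n_x(t)$ be the number of points of $R$ at distance at most $t$ from $x$. Suppose that $r>0$ satisfies $n_x(r)<q$ for all $x\in R$. Since $\sigma=1/80$, each $x\in R$ has a radius $r_x\in\{4^{-1}r,\dots,4^{-80}r\}$ with $n_x(4r_x)\le q^\sigma n_x(r_x)$. Scan $R$ by non-increasing $r_x$, and keep $x$ if $d(x,y)>2r_x+2r_y$ for every $y$ kept before. Every point of $R$ is within $4r_y$ of a kept point $y$, so $\sum_yn_y(r_y)\ge q^{-\sigma}|R|$, the sum being over kept points. Their functions $\psi_y=\min\{1,(2-d(y,\cdot)/r_y)_+\}$ have disjoint supports. Each equals $1$ on $n_y(r_y)<q$ points of $R$, and vanishes on at least $|R|-q\ge q$ points of $R$. Hence $\E(\psi_y)\ge\beta q^{-\sigma}n_y(r_y)$, and \eqref{eq:lip} gives $\beta q^{-2\sigma}|R|\le4\cdot16^{80}/r^2$. The claim follows.

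\smallskip
Assume first that $q\le M/2$. Starting from $R=T$, and as long as $|R|\ge2q$, remove from $R$ a group of $q$ points lying in a ball given by the claim. Call the center of this ball the center of the group. The distances from the removed points to their centers add up to $O(q^\sigma\sum_{i\le M}i^{-1/2})=O(q^\sigma M^{1/2})$.

Let $A$ be the last group and $R$ the set of fewer than $2q$ remaining points. Let $n(t)$ count the points of $R$ at distance at least $t$ from $A$. Linkedness and \eqref{eq:lip}, applied to $\min\{1,d(\cdot,A)/t\}$, give $\beta\min(n(t),q)^{1-\sigma}\le4/t^2$. Therefore
$$\sum_{x\in R}d(x,A)=\int_0^\infty n(t)\,dt\le\int_0^\infty\min\Bigl\{2q,\frac{8q^\sigma}{\beta t^2}\Bigr\}dt=O\bigl(q^{(1+\sigma)/2}\bigr)=O(q^\sigma M^{1/2}).$$
Add $R$ to the group $A$. We obtain a partition of $T$ into groups of size at least $q$, in which the average distance from a terminal to its center is $O(q^\sigma M^{-1/2})$. If $q>M/2$, the construction with $M/2$ in place of $q$ produces a single group, and the same conclusion holds.

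Choose $x$ uniformly in $T$ and $y$ uniformly in the group of $x$. Join them by a shortest path, chosen compatibly with reversal. The law $\nu'$ of this path is $q$-mixing, and $\langle s,\ell_{\nu'}\rangle\le\Ex\,[s(x)+d(x,y)]=O(q^\sigma M^{-1/2})$.
\end{proof}

\subsection{Random trees and stars}\label{sec:objects}
Put $L=\lfloor\frac1{20}\log_2M\rfloor$. For $1\le\rho\le2L$, let $\nu_\rho$ be the measure given by Proposition~\ref{prop:paths} for $q=2^{10\rho}\le M$. Independent paths with laws $\nu_\rho$ and $\nu_{\rho'}$ meet with probability at most
\begin{equation}\label{eq:meet}
\Lambda\,2^{(\rho+\rho')/8}/M .
\end{equation}

Consider an abstract tree in which each edge $e$ has a \emph{rank} $\rho(e)\in\{1,\dots,2L\}$. A \emph{drawing} of it places each node at a terminal, and assigns to each edge $e$ a path $\gamma_e$ between the corresponding terminals, called a \emph{link}. Links are allowed to intersect. In the \emph{random drawing}, the family $(\gamma_e)$ has probability $M^{-1}\prod_eM\nu_{\rho(e)}(\gamma_e)$. Equivalently, we place any one node uniformly and proceed outwards, sampling each link from its law conditioned on its first vertex. We use three properties.
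\begin{enumerate}[(D1)]
\item Each node is uniform on $T$, and each link of rank $\rho$ has law $\nu_\rho$.
\item Take independent random drawings of two trees, and one node in each. These nodes are placed at the same terminal with probability $1/M$. Conditionally on this event, we get the random drawing of the tree obtained by gluing the two nodes.
\item If the path between two nodes contains an edge of rank $\rho$, they are placed at the same terminal with probability at most $2^{-10\rho}$.
\end{enumerate}
The first two are immediate from the definition. For (D3), the transition matrix between the two nodes is a product of doubly stochastic matrices, one of which has all entries at most $2^{-10\rho}$, and the product inherits this bound.

Let $j_0\ge1$ be a constant depending on $\Lambda$, to be fixed in Lemma~\ref{lem:good}. For each \emph{stage} $j\in\{j_0,\dots,L\}$ we take the following \emph{objects}.
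\begin{itemize}
\item $2^{-j-L}M$ complete binary \emph{trees} of height $L$. The leaves have height $0$, and an edge between heights $l-1$ and $l$ has rank $j+l$. The \emph{branch} of a leaf consists of the $L$ links between it and the root.
\item $2^{-5j}M$ \emph{stars}, each with $2^{4j}$ edges of rank $j$. Their links are called \emph{arms}.
\end{itemize}
All objects are drawn at random, independently. Stage $j$ has $2^{-j}M$ leaves and $2^{-j}M$ arms. Each stage $j\leq\rho$ contributes at most $2\cdot2^{-\rho}M$ links of rank $\rho$, so there are at most $2\rho\,2^{-\rho}M$ such links in all.

An \emph{incidence} is a pair $(a,b)$, where $a$ is an arm of a star $S$, $b$ is a leaf of a tree $Y$ of the same stage, and the outer end of $a$ is placed at the same terminal as $b$. The incidence is \emph{clean} if neither $a$ nor any link of the branch of $b$ meets a link of equal or higher rank belonging to an object other than $S$ and $Y$.

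\begin{lemma}\label{lem:clean}
Let $(a,b)$ and $(a',b')$ be clean incidences, of any stages, between $S,Y$ and between $S',Y'$ respectively. If $S\ne S'$, then $a$ and $a'$ are disjoint. If $Y\ne Y'$, then the branch of $b'$ is disjoint from the branch of $b$ and from $a$.
\end{lemma}

\begin{proof}
Of two links that meet, one has rank at most that of the other. This settles the case of two arms and that of two branches. Suppose that $a$ meets a link $e$ of the branch of $b'$, with $Y'\neq Y$. Since $(a,b)$ is clean, $e$ has lower rank than $a$. Then $S$ belongs to a later stage than $Y'$, so $S\ne S'$, and $(a',b')$ is not clean.
\end{proof}

Call a star $S$ of stage $j$ \emph{good} if
\begin{enumerate}[(i)]
\item it has at least $2^{3j-2}$ clean incidences;
\item it has at most one incidence with each tree;
\item no two distinct trees, incident to $S$ through distinct arms, are both incident to another star.
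\end{enumerate}

\begin{lemma}\label{lem:good}
If $j_0$ is large enough in terms of $\Lambda$, then with probability at least $0.9$, at least half of the stars of every stage are good.
\end{lemma}

\begin{proof}
Implied constants in this proof are absolute. Fix a star $S$ of stage $j$. Let $I_Y$ be its number of incidences with the tree $Y$, and let $I=\sum_YI_Y$, so that $\Ex I=2^{3j}$. For two leaves of a tree, let $l(b,b')$ be the height of their lowest common ancestor. Given $b$, at most $2^l$ leaves $b'$ have $l(b,b')\le l$.

\emph{Condition} (ii). Condition on $(a,b)$ being an incidence between $S$ and $Y$, and let $(a',b')$ be another pair formed by an arm of $S$ and a leaf of $Y$. In the glued tree, the path from the end of $a'$ to $b'$ contains an edge of rank $j+l(b,b')$; when $b'=b$, this edge is $a$. By (D2) and (D3),
\begin{equation}\label{eq:double}
\sum_Y\Ex\,I_Y(I_Y-1)\le2^{3j}\cdot2^{4j}\sum_{l\ge0}2^l\,2^{-10(j+l)}\le2\cdot2^{-3j}.
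\end{equation}
This bounds the probability that (ii) fails.

\emph{Condition} (iii). If (iii) fails, there are distinct trees $Y,Y'$, incidences $(a,b),(a',b')$ of $S$ with $a\ne a'$, and incidences $(\tilde a,\tilde b),(\tilde a',\tilde b')$ of another star, where $b,\tilde b\in Y$ and $b',\tilde b'\in Y'$. There are at most $(2^{4j}\cdot2^{-j}M)^2$ choices for $a,b,a',b'$, and $2^{3j}M$ choices for $\tilde a,\tilde a'$. There are at most $4^l$ choices for $\tilde b,\tilde b'$ with $\max\{l(b,\tilde b),l(b',\tilde b')\}=l$. By (D2), the first three incidences occur with probability $M^{-3}$ and glue the four objects into one tree. In this tree, the path from the end of $\tilde a'$ to $\tilde b'$ contains an edge of rank $j+l$; when $l=0$, we can take $a$. By (D3), condition (iii) fails with probability at most
$$2^{9j}\sum_{l\ge0}4^l\,2^{-10(j+l)}\le2\cdot2^{-j}.$$

\emph{Condition} (i). Given the drawing of $S$, the variables $I_Y$ are independent, and their means do not depend on this drawing. So $\operatorname{Var}I\le\sum_Y\Ex I_Y^2\le2^{3j+1}$ by \eqref{eq:double}, and $I<2^{3j-1}$ has probability at most $8\cdot2^{-3j}$.

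Now condition on $(a,b)$ being an incidence between $S$ and $Y$. Each link of $S$ or $Y$ keeps its law, by (D1) and (D2), and remains independent of the other objects. By \eqref{eq:meet}, such a link of rank $\rho$ meets a link of equal or higher rank of a third object with probability at most
$$\sum_{\rho'\ge\rho}2\rho'\,2^{-\rho'}\Lambda\,2^{(\rho+\rho')/8}=O(\Lambda\rho\,2^{-3\rho/4}).$$
The arm $a$ and the branch of $b$ have one link of each rank $j,\dots,j+L$. So the incidence fails to be clean with conditional probability $O(\Lambda2^{-j/2})$. By Markov's inequality, $S$ has more than $2^{3j-2}$ incidences that are not clean with probability $O(\Lambda2^{-j/2})$.

Altogether $S$ fails to be good with probability $O(\Lambda2^{-j/2})$. By Markov's inequality again, more than half of the stars of stage $j$ fail with probability $O(\Lambda2^{-j/2})$. The sum over $j\ge j_0$ is at most $0.1$ for $j_0$ large.
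\end{proof}

\subsection{Proof of Theorem~\ref{thm:clique}}
From now on, implied constants depend only on $\beta$. Put
$$\delta=10^{-5},\qquad\varepsilon^2=\delta^2\,2^{-5j_0}/12,\qquad h=\lfloor\varepsilon\sqrt M\rfloor .$$
Give each tree a uniform random \emph{color} in $\{1,\dots,h\}$, and each color $i$ a uniform random terminal $z_i$. These choices are independent of each other and of the drawings. Let $\nu_*$ be the measure of Proposition~\ref{prop:paths} for $q=M$; the two ends of a $\nu_*$-path are independent and uniform. For each tree, of color $i$ say, sample independently a path from $\nu_*$ conditioned to join the root of the tree to $z_i$. We call this path the \emph{trunk} of the tree.

\medskip\noindent\emph{Step 1: almost all pairs of colors are joined by stars.}
In this step we fix drawings satisfying the conclusion of Lemma~\ref{lem:good}, and only the colors are random. Write $u=j-j_0$. In stage $j$, retain exactly half of the stars, all of them good, and for each of them retain $d_j:=2^{3u+1}\le2^{3j-2}$ clean incidences. By (ii) and Lemma~\ref{lem:clean}, the retained incidences of a star involve $d_j$ distinct trees, which we call its trees, and no arm or leaf lies in two retained incidences.

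Let $\Gamma_j$ be the graph on the trees of stage $j$ in which two trees are adjacent if they are trees of the same retained star. By (iii) this star is unique. So the number of oriented edges of $\Gamma_j$ is
$$\tfrac12\,2^{-5j}M\,d_j(d_j-1)\ge2^{u-5j_0}M .$$
The degrees in $\Gamma_j$ are at most $2^Ld_j\le2^{4L}\le M^{1/5}\le h$.

We treat the stages in increasing order. Along the way we discard some colors, and maintain a graph $\Pi_j$ of \emph{missing} pairs on the remaining ones. It depends only on the colors of the trees of stages before $j$, and has degrees at most $p_jh$, where
$$p_{j_0}=1,\qquad p_j=\delta\,2^{-7u}\quad(u\ge1).$$
Initially $\Pi_{j_0}$ is complete. A retained star of stage $j$ \emph{serves} the pair $\{i,i'\}\in\Pi_j$ if exactly one of the $\binom{d_j}2$ pairs of its trees is colored by a pair of $\Pi_j$, and this pair of colors is $\{i,i'\}$. A star serves at most one pair. To obtain $\Pi_{j+1}$, delete from $\Pi_j$ the pairs that are served, and then discard the colors whose degree still exceeds $p_{j+1}h$.

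Condition on the earlier stages and fix $\{i,i'\}\in\Pi_j$. Let $N$ count the oriented edges of $\Gamma_j$ colored $(i,i')$. Its mean $\xi$ satisfies $\xi\ge2^{u-5j_0}\varepsilon^{-2}=12\cdot2^u/\delta^2$. Two distinct oriented edges are positively correlated only if they have the same tail or the same head, and then their covariance is at most $h^{-3}$. As the degrees of $\Gamma_j$ are at most $h$, we get $\operatorname{Var}N\le3\xi$. So $N<\xi/2$ has probability at most $12/\xi\le\delta^22^{-u}$.

Let $N'$ count those of these $N$ edges whose star does not serve $\{i,i'\}$. If $u=0$, then $d_j=2$ and $N'=0$. Let $u\ge1$, and condition on one edge being colored $(i,i')$. Any other pair of trees of its star contains a tree whose color is still uniform and independent, so this pair is colored by a pair of $\Pi_j$ with probability at most $p_j$. Hence $\Ex N'\le\xi d_j^2p_j/2$, and $N'\ge\xi/2$ has probability at most $d_j^2p_j=4\delta2^{-u}$.

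If $N>N'$, the pair is served. So it remains unserved with probability at most $\theta_j$, where $\theta_{j_0}=\delta^2$ and $\theta_j=5\delta2^{-u}$ for $u\ge1$. By Markov's inequality, a given color is discarded at stage $j$ with probability at most $\theta_jp_j/p_{j+1}$, and
$$\sum_j\theta_jp_j/p_{j+1}\le2^7\delta+2^7\cdot5\delta<1/100 .$$
Thus, with probability at least $0.9$, at most $h/10$ colors are ever discarded. Every pair of remaining colors is then served by a star, except for the pairs of $\Pi_{L+1}$, whose number is $O(2^{-7L}h^2)=O(M^{13/20})$.

\medskip\noindent\emph{Step 2: the trunks do little damage.}
In this step the drawings are random again. An arm is \emph{spoiled} if it meets a trunk. A leaf of a tree $Y$ is \emph{spoiled} if its branch meets the trunk of another tree, or if the trunk of $Y$ meets the trunk of a tree of another color.

Given all the colors, the trunk of a tree $Y'$ has law $\nu_*$. It is independent of every object other than $Y'$, and of the trunks of the trees of other colors. By Proposition~\ref{prop:paths}, it meets any given link or trunk of these kinds with probability at most $\Lambda M^{2\sigma-1}$. There are at most $2^{-L}M\le2M^{19/20}$ trees. So a given arm or leaf is spoiled with probability at most $2\Lambda(L+1)M^{-1/40}$. There are at most $2M$ arms and leaves. For $M$ large, with probability at least $0.9$, at most $M^{49/50}$ of them are spoiled.

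\medskip\noindent\emph{Step 3: an almost complete minor.}
With probability at least $0.7$, the conclusions of Lemma~\ref{lem:good} and of Steps 1 and 2 hold together. Fix such an outcome. For each served pair $\{i,i'\}$ of remaining colors, choose a star serving it, and let $(a,b)$ and $(a',b')$ be its retained incidences with its trees of colors $i$ and $i'$. Drop the pair if one of $a,b,a',b'$ is spoiled. No arm or leaf is used twice, so at most $M^{49/50}$ pairs are dropped. The pairs that are left form a graph $F$ on at least $0.9h$ colors, with $O(M^{49/50})=O(h^{2-1/25})$ non-edges.

For a color $i$ that is not isolated in $F$, let $B_i$ be the union of the branches of the leaves of color $i$ used by edges of $F$, together with the trunks of their trees. It is connected, because all these trunks end at $z_i$. The sets $B_i$ are pairwise disjoint, by Lemma~\ref{lem:clean} and because the leaves used are not spoiled.

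For an edge $\{i,i'\}$ of $F$, the union $a\cup a'$ of its two arms is connected and meets $B_i$ and $B_{i'}$. It meets no other $B_{i''}$, by Lemma~\ref{lem:clean} and because these arms are not spoiled. It therefore contains a path from $B_i$ to $B_{i'}$ whose interior avoids all the branch sets. Different edges of $F$ use different stars, so these paths are disjoint, again by Lemma~\ref{lem:clean}. Thus $F$, with its isolated vertices removed, is a minor of $G$.

\medskip\noindent\emph{Step 4: a complete minor.}
Delete from $F$ the $o(h)$ vertices with more than $h^{1-1/30}$ non-neighbors. At least $h/2$ vertices remain, none of them isolated. Choose at random $\lfloor h/122\rfloor$ disjoint groups of $61$ of these vertices. A given group fails to be a clique with probability $O(h^{-1/30})$. Two given groups have no edge between them with probability $O(h^{-61/30})=o(h^{-2})$, since the second one would consist of non-neighbors of the first vertex of the first one. So for some choice, any two groups are joined by an edge and at least half of the groups are cliques. Contracting these cliques gives a complete minor of order at least $h/300$. Since $h=\lfloor\varepsilon\sqrt M\rfloor$, the theorem is proved. \qed

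\section{Eigenvalues of graphs}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
We may assume $D>0$. Put $m=\min\{\lambda_k(c,\mu)\mu/D,\,2\}$. Then $(G,c/D)$ is a unit network and $\lambda_k(c/D,m)\ge1$. Theorem~\ref{thm:transfer} provides a minor $G'$ and a set $T$. By Proposition~\ref{prop:split} and Theorem~\ref{thm:clique}, $G'$ contains at most $k$ vertex-disjoint complete minors, whose orders satisfy $\sum h_i^2\ge\alpha|T|/2$ with $\alpha$ universal. Since also $\hk(G)\ge k$,
$$m(V)\le1920|T|+2k\le(3840/\alpha+2)\,\hk(G).$$
Multiplying by $D$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c=1$ and $D=\dm$. For $\mu=1$ we have $\lambda_k(c,\mu)=\lambda_k(G)\le2\dm$. For $\mu(v)=c(v)$ we have $\lambda_k(c,\mu)=\lambda_k^{\nr}(G)\le2$. In both cases $\lambda_k(c,\mu)\mu(v)\le2D$ for all $v$, so Theorem~\ref{thm:weighted} reads $\lambda_k(c,\mu)\,\mu(V)\le C\dm\hk(G)$.
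\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $G$ has no $K_h$ minor, then $\hk(G)\le k(h-1)^2$, which gives (a). For (b), let $K_{h_1}\sqcup\dots\sqcup K_{h_k}$ be a minor of $G$. It embeds in any surface in which $G$ does, so Euler's formula gives $\sum\binom{h_i}2\le3\sum h_i+3\,\eg(G)$. Using $7h_i\le(h_i^2+49)/2$, we obtain
\begin{equation}\label{eq:genus}
\hk(G)\le12\,\eg(G)+49k .\qedhere
\end{equation}
\end{proof}

\begin{remark}\label{rem:tight}
Theorem~\ref{thm:main} is tight simultaneously in all its parameters; for the two classes of Corollary~\ref{cor:main}, matching lower bounds are also given in \cite{KS}. Let $d\ge3$, let $h_1,\dots,h_k\ge1$, and let $s$ be a power of two. Take cubic expanders $X_i$ on $\Theta(h_i^2)$ vertices. Replace each edge of $X_i$ by $t=\lfloor d/3\rfloor$ paths of length two, and join the midpoint of each path to the root of a new complete binary tree with $s$ leaves. Call the result $G_i$. Chain the $G_i$ by bridges between distinct leaves to form $G$. Then $\dm\le d$ and $n=\Theta(sd\sum h_i^2)$.

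Let $f$ be a function on $G_i$, with energy $\E(f)$ and with mean $\bar f$ over $V(X_i)$. On each binary tree, Cauchy--Schwarz with geometric weights along the branches bounds the sum of the squared deviations of $f$ from its value at the attached midpoint by $O(s)$ times the energy of the tree and its attaching edge. Hence
$$\sum_{V(G_i)}(f-\bar f)^2=O\Bigl(s\,\E(f)+st\sum_{V(X_i)}(f-\bar f)^2\Bigr)=O\bigl(s\,\E(f)\bigr),$$
because $X_i$ is an expander and the energy of $f$ on $X_i$ is at most $2\E(f)/t$. It follows that
$$\lambda_k(G)\ge\min_i\lambda_1(G_i)=\Omega(1/s)=\Omega\Bigl(d\sum h_i^2/n\Bigr).$$
Each $G_i$ has genus $O(h_i^2)$, so $\hk(G)=O(\sum h_i^2)$ by \eqref{eq:genus}. If all $h_i$ equal $h$, then $G$ has no complete minor of order more than $O(h)$, which shows that (a) is tight. Taking $h_1=\lceil\sqrt g\,\rceil$ and $h_2=\dots=h_k=1$ does the same for (b).
\end{remark}

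\section{Other spectra and spectral partitioning}\label{sec:appl}

For $B\subseteq V$ and $k<|B|$, the $k$-th \emph{Steklov eigenvalue} of $(G,B)$ is $\lambda_k(1,\one_B)$. For a positive probability measure $\pi$ on $V$ and $k<n$, the $k$-th \emph{reweighted eigenvalue} $\lambda_k^*(G,\pi)$ of Kwok, Lau and Tung \cite{KLT} is the maximum of $\lambda_k(c,\pi)$ over the conductances with $c(v)\le\pi(v)$ for all $v$. As everywhere in this paper, indices start at $0$.

\begin{cor}
For a universal constant $C$ and $k\ge1$ in the above ranges,
$$\lambda_k(1,\one_B)\le C\,\frac{\dm\,\hk(G)}{|B|}\qquad\text{and}\qquad\lambda_k^*(G,\pi)\le C\,\hk(G)\,\|\pi\|_\infty .$$
\end{cor}

\begin{proof}
We have $\E(f)\le2\sum c(v)f(v)^2$. Testing on functions supported in $B$ gives $\lambda_k(1,\one_B)\le2\dm$, and likewise $\lambda_k(c,\pi)\le2$. Apply Theorem~\ref{thm:weighted} with $D=\dm$ and with $D=\|\pi\|_\infty$ respectively.
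\end{proof}

For $K_h$-minor-free graphs, both bounds improve those of \cite{KS} by a factor $\log^2h$.

Finally, let $G$ have no $K_h$ minor. By Cheeger's inequality in the form used in \cite{ST}, some level set of a Fiedler vector of a connected graph $H$ defines a cut with at most $\sqrt{2\dm\lambda_1(H)}\,|S|$ edges, where $S$ is the smaller side. As long as a component $H$ has more than $2n/3$ vertices, cut it in this way. By Corollary~\ref{cor:main}, each cut has $O(\dm h|S|/\sqrt n)$ edges, and the successive sets $S$ are disjoint. So spectral partitioning finds, without knowing $h$, a set of $O(\dm h\sqrt n)$ edges whose removal leaves components of size at most $2n/3$. For bounded valence, this is the optimal order of separator size established in \cite{CLS,Lin}.

\end{document}
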